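\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\Sym}{\mathfrak{S}_5}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cl}[1]{\mathrm{#1}}
\newcommand{\tr}[1]{\xrightarrow{\;#1\;}}
\newcommand{\Eval}{\mathit{Eval}}
\newcommand{\Run}{\mathit{Run}}
\newcommand{\Step}{\mathit{Step}}
\newcommand{\Next}{\mathit{Next}}

\title{Automatic Groups, Rational Graphs\\ and the Complexity of the Word Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A group is asynchronously automatic when its elements have a regular
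language of normal forms on which multiplication by each generator is
recognized by a two-tape automaton. Its word problem can then be solved
in exponential time. In 1992, Epstein, Cannon, Holt, Levy, Paterson and
Thurston asked whether polynomial time always suffices.

We construct an asynchronously automatic group with a PSPACE-complete
word problem, so the answer is positive if and only if
$\cl{P}=\cl{PSPACE}$. The group is an HNN extension of a free group
along subgroups of finite index. The synchronous part of the
construction gives a biautomatic group with a P-complete word problem,
which answers a question of Cai. The compressed word problems of these
two groups are EXPSPACE-complete and EXPTIME-complete respectively. The
proofs carry over to groups the correspondence between tiling systems
and rational graphs due to Carayol and Meyer.
\end{abstract}

\section{Introduction}

The word problem of a finitely generated group asks whether a given
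product of generators is the identity. It is undecidable for some
finitely presented groups, and much of algorithmic group theory looks
for structure that makes it tractable. A central example is the theory
of automatic groups \cite{ECH}, where group elements are represented by
the words of a regular language and multiplication by a generator is
recognized by a finite automaton with two tapes. If the two heads move
together, the group is \emph{automatic} and its word problem takes
quadratic time. If they may move independently, the group is
\emph{asynchronously automatic}. This larger family contains the
Baumslag--Solitar groups and all HNN extensions of finitely generated
free groups along finitely generated subgroups \cite{BGSS}. Normal
forms may now be exponentially long, and the general algorithm takes
exponential time.

Whether every asynchronously automatic group has a polynomial-time word
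problem was asked in \cite{ECH}, and is recorded as open in the survey
of Rees \cite[Section~2.2]{Rees}. In several cases the long normal
forms can be compressed. Schleimer obtained polynomial time in this way
for free-by-cyclic groups \cite{Sch}. Lohrey did so for ascending HNN
extensions of free groups and for HNN extensions of hyperbolic groups
along cyclic subgroups, leaving open the case of a free group with
arbitrary finitely generated associated subgroups \cite{Loh23}. On the
synchronous side, Cai asked whether an automatic group can have a
P-complete word problem \cite{Cai}, and Lohrey found an automatic
\emph{monoid} with this property \cite{Loh05}. The familiar examples
are unlikely candidates, since the word problem is in LogCFL for
hyperbolic groups \cite{Loh05} and in logarithmic space for groups of
integer matrices \cite{LZ}. For both families of groups, the best
earlier lower bounds that we know of are those inherited from free
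groups: $\cl{NC}^1$-hardness for the word problem \cite{Rob} and
P-hardness for its compressed version \cite{Loh06}.

We determine the worst-case complexity of both problems in both
families. The results are listed in Table~\ref{tab}. An entry
``$\mathcal C$-complete'' means that the problem is in $\mathcal C$ for
every group of the family, and is $\mathcal C$-hard for one fixed group
of the family. In particular, the question of \cite{ECH} is equivalent
to the question whether $\cl{P}=\cl{PSPACE}$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l||c|c}
\textbf{Family of groups} & \textbf{Word problem} &
\textbf{Compressed word problem}\\ \hline\hline
Hyperbolic & in LogCFL \cite{Loh05} & P-complete \cite{HLS}\\ \hline
Automatic or biautomatic & P-complete [\ref{thm:sync}] &
EXPTIME-complete [\ref{thm:sync}]\\ \hline
Asynchronously automatic & PSPACE-complete [\ref{thm:async}] &
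EXPSPACE-complete [\ref{thm:async}]\\ \hline
\end{tabular}
\caption{Families of groups and the complexity of their word problems.}
\label{tab}
\end{table}

Our method comes from the theory of rational graphs, whose vertices are
words and whose edges are given by transducers. Their path languages
are the context-sensitive languages \cite{MS}. Carayol and Meyer
\cite{CM} proved this by identifying a path with a tiled picture, one
column per vertex. To start from a single vertex with finite
out-degree, they first iterate a transducer that multiplies lengths,
until the column is exponentially tall, and then let synchronous
transducers fill in the picture. We follow this plan inside a group.
The obstacle is that the transducers of \cite{CM} guess the next
column, whereas ours must define isomorphisms between subgroups of a
free group. They are deterministic in all four directions, so they can
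neither guess nor forget, and they cannot even shift a word by one
position. We obtain shifts from iterated prefix sums, isolate
independent computations by following each with its mirror image, and
replace guessing by exponentially many computations run side by side.

Several other known ideas are used. The link between bireversible
transducers, commensurators of free groups and square complexes is from
\cite{MNS,GM}, and its tiling counterpart appears in \cite{KP}. Inverse
transducers were recently used by Carvalho to prove the Post
correspondence problem undecidable in free groups \cite{Car}. We borrow
uncomputation from Bennett \cite{Ben}, second-order rules from Fredkin
(see \cite{TM}), multiplication by commutators from Ben-Or and Cleve
\cite{BC}, and a description of PSPACE from Cai and Furst \cite{CF},
which rests on Barrington's theorem \cite{Bar}. Barrington's theorem
has already given PSPACE-hardness for the word problem of an automaton
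group \cite{WW} and for compressed word problems of other groups
\cite{BFLW}. Despite their name, automaton groups are a different
notion: they are generated by transformations of words, and need not be
finitely presented.

\medskip\noindent\textbf{Outline.} Section~\ref{sec:defs} contains the
definitions and the upper bounds. Section~\ref{sec:groups} associates a
group with a system of transducers. Section~\ref{sec:sync} simulates
time-bounded machines with synchronous transducers and treats automatic
groups. Section~\ref{sec:async} adds transducers that change lengths,
and treats asynchronously automatic groups.

\section{Definitions}
\label{sec:defs}

\subsection{Notations}

We write $F(A)$ for the free group on a finite alphabet $A$, $\Ft$ for
the field with two elements, and $\Sym$ for the symmetric group on five
points. The binary digits of an integer $j\ge0$ are
$b_i(j)=\lfloor j/2^i\rfloor \bmod 2$.

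Let $G$ be a group with a finite generating set $Y$ closed under
inversion. The \emph{word problem} of $G$ is the set of words over $Y$
that represent $1$. A \emph{straight-line program} (SLP) is an acyclic
context-free grammar with one rule per nonterminal, so that it
generates a single word. The \emph{compressed word problem} is the set
of SLPs whose word represents $1$. Hardness refers to logarithmic-space
reductions for P and PSPACE, and to polynomial-time reductions for
EXPTIME and EXPSPACE.

A family of words indexed by a fixed number of positive integers is
\emph{uniform} if two conditions hold: the word can be computed in
logarithmic space from the indices written in unary, and an SLP for it
can be computed in polynomial time from the indices written in binary.
Uniformity is preserved by concatenation, by inversion, and by raising
to a power given by an index.

\subsection{Automatic groups and rational graphs}

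Let $L\subseteq Y^*$ be a regular language that maps onto $G$. For
$y\in Y\cup\{1\}$, put
\[
R_y=\{(u,v)\in L\times L \mid uy=v \text{ in } G\}.
\]
The group is \emph{asynchronously automatic} if $L$ can be chosen so
that each $R_y$ is accepted by a deterministic two-tape automaton with
end markers. It is \emph{automatic} if these automata can be taken to
move both heads together, the shorter word being padded at its end. It
is \emph{biautomatic} if the same also holds for left multiplication.
We refer to \cite{ECH} for details.

A \emph{rational graph} has words as vertices, and its edges with any
given label form a rational relation. The labels of the paths between
two regular sets of vertices form a context-sensitive language
\cite{MS,CM}. This gives the upper bounds of Table~\ref{tab}.

\begin{prop}\label{prop:upper}
For an automatic group, the word problem is in $\cl{P}$ and the
compressed word problem is in $\cl{EXPTIME}$. For an asynchronously
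automatic group, they are in $\cl{PSPACE}$ and $\cl{EXPSPACE}$
respectively.
\end{prop}

\begin{proof}
The word problem of an automatic group takes quadratic time \cite{ECH}.
In the asynchronous case the relations $(R_y)_{y\in Y}$ define a
rational graph. Fix $u_0\in L$. A nonempty word represents $1$ exactly
when it labels a path from $u_0$ to $u_0$. So the word problem is
context-sensitive, and hence in PSPACE. The bounds for compressed words
follow by expanding the SLP.
\end{proof}

We use two known sources of such groups.

\begin{thm}[\cite{BGSS}]\label{thm:bgss}
An HNN extension of a finitely generated free group, with finitely many
stable letters and finitely generated associated subgroups, is
asynchronously automatic.
\end{thm}

\begin{thm}[\cite{NR}]\label{thm:nr}
The fundamental group of a compact non-positively curved cube complex
is biautomatic.
\end{thm}

\subsection{Transducers over a free group}

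A \emph{transducer} over $A$ has a finite set of states and a finite
set of transitions $p\tr{a/v}q$, with input $a\in A$ and output
$v\in F(A)$. A path may also follow a transition backwards, as
$q\tr{a^{-1}/v^{-1}}p$. The label $u/v$ of a path consists of the
product of its inputs and the product of its outputs.

A transducer is \emph{bireversible} if all its outputs are letters of
$A$ and each of the four pairs
\[
(\text{source},\text{input}),\quad(\text{target},\text{input}),\quad
(\text{source},\text{output}),\quad(\text{target},\text{output})
\]
takes every possible value on exactly one transition. We also regard an
automorphism $\varphi$ of $F(A)$ as a transducer with one state, again
called $\varphi$, and one loop $a/\varphi(a)$ for each $a\in A$.

\begin{defi}
A \emph{system} is a finite family of transducers over a common
alphabet, with disjoint sets of states, each of which is bireversible
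or an automorphism. It is \emph{synchronous} if all its members are
bireversible.
\end{defi}

\section{The group of a system of transducers}
\label{sec:groups}

This section reduces our task to a programming problem.
Proposition~\ref{prop:group} shows that every system defines an
asynchronously automatic group, and that this group is biautomatic for
a synchronous system. Lemma~\ref{lem:path} shows that conjugation in
the group runs the transducers. Lemma~\ref{lem:acc} then provides all
the bireversible transducers that we need.

\subsection{From transducers to groups}

For a system $\T$ with alphabet $A$ and set of states $Q$, let
\[
G(\T)=\big\langle\, A\cup Q \;\big|\; pa=vq
\text{ for every transition } p\tr{a/v}q \,\big\rangle .
\]
In the synchronous case each relation is a square tile, with the input
on the left, the output on the right, and the two states at the top and
bottom. A path of a transducer is a column of tiles, and a sequence of
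transducers fills a picture, as in \cite{CM}.

\begin{prop}\label{prop:group}
The group $G(\T)$ is an HNN extension of $F(A)$ with finitely many
stable letters and associated subgroups of finite index. In particular
it contains $F(A)$ and is asynchronously automatic. If $\T$ is
synchronous, then $G(\T)$ acts freely and cocompactly on a product of
two regular trees, and is biautomatic.
\end{prop}

\begin{proof}
In each connected component of each transducer, choose a spanning tree
with root $t$. Let $u_p/v_p$ label the tree path from $t$ to $p$. The
relations of the tree transitions amount to $p=v_p^{-1}tu_p$, and we
use them to eliminate every state other than $t$. The relation of any
other transition $p\tr{a/v}q$ becomes
\[
t\,(u_p\,a\,u_q^{-1})\,t^{-1}=v_p\,v\,v_q^{-1}.
\]
The input labels make the component a finite covering of the bouquet of
circles indexed by $A$. Hence the elements $u_pau_q^{-1}$ form a basis
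of a subgroup of finite index in $F(A)$. For a bireversible transducer,
the output labels give the same conclusion for the elements
$v_pvv_q^{-1}$. For an automorphism, these elements form a basis of
$F(A)$. The presentation is therefore that of an HNN extension, and
Theorem~\ref{thm:bgss} applies.

If $\T$ is synchronous, the original presentation complex is a square
complex with one vertex. The four corners of the square of
$p\tr{a/b}q$ correspond to the pairs $(p,a)$, $(q,a)$, $(p,b)$ and
$(q,b)$. Bireversibility thus says that the link of the vertex is the
complete bipartite graph on $Q^{\pm1}$ and $A^{\pm1}$. Such a complex
is non-positively curved, and its universal cover is a product of two
regular trees \cite{BM,GM}. We conclude by Theorem~\ref{thm:nr}.
\end{proof}

\subsection{Programs}

A \emph{program} is a word $\pi$ over $Q^{\pm1}$. For $u,v\in F(A)$, we
say that $\pi$ \emph{sends $u$ to $v$} if $\pi u\pi^{-1}=v$ in $G(\T)$.
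In that case $\pi^{-1}$ sends $v$ to $u$. This relation is compatible
with products and inverses in $F(A)$. We write $\pi_1;\pi_2$ for the
word $\pi_2\pi_1$, which performs $\pi_1$ and then $\pi_2$. An
automorphism $\varphi$ of the system sends every $u$ to $\varphi(u)$.

\begin{lem}\label{lem:path}
Suppose that a path from $t$ to $q$ has label $u/v$, and that $q$
carries a loop $c/c'$. Then $t$ sends $ucu^{-1}$ to $vc'v^{-1}$.
\end{lem}

\begin{proof}
Multiplying the relations along the path gives $tu=vq$, and the loop
gives $qcq^{-1}=c'$. Hence
$t\,ucu^{-1}\,t^{-1}=v\,qcq^{-1}\,v^{-1}=vc'v^{-1}$.
\end{proof}

\subsection{Accumulators}

\begin{defi}
An \emph{accumulator} is given by a finite group $H$, a \emph{weight}
map $\omega:A\to H$, and permutations $(\theta_h)_{h\in H}$ of $A$ such
that $\omega\circ\theta_h=\omega$. Its states are the elements of $H$,
and its transitions are
\[
h\tr{a/\theta_h(a)}h\,\omega(a)\qquad(h\in H,\ a\in A).
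\]
\end{defi}

In a program, the name of an accumulator stands for the state given by
the identity of $H$. When we describe an accumulator, every weight that
we do not specify is trivial, and every letter whose image we do not
specify is fixed by $\theta_h$.

\begin{lem}\label{lem:acc}
Every accumulator is bireversible.
\end{lem}

\begin{proof}
The input and the output of a transition have the same weight. Given
either of them, the source and the target therefore determine each
other bijectively. Given the source $h$, the input and the output
determine each other through the permutation $\theta_h$.
\end{proof}

\section{Synchronous transducers and time-bounded machines}
\label{sec:sync}

We now compute with accumulators. We first fix a format for data, then
show in Lemma~\ref{lem:shift} how to move information along a word.
Proposition~\ref{prop:eval} uses this to evaluate any polynomial-time
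function without leaving garbage. Theorem~\ref{thm:sync} follows at
once, and the proposition will be used again in
Section~\ref{sec:async}.

\subsection{Blocks}

Let $K\ge3$ and $\Gamma=\Ft^7$. The alphabet $A$ consists of:
\begin{itemize}
\item the \emph{cells}, which are the vectors
$(\xi_1,\dots,\xi_K)\in\Ft^K$;
\item the \emph{pivots} $c_\gamma$, for $\gamma\in\Gamma$;
\item four \emph{neutral} letters $r,s,e,e'$, needed only in
Section~\ref{sec:async}.
\end{itemize}
A \emph{block} of width $N$ is a word $uc_\gamma u^{-1}$, where $u$ is
a sequence of $N$ cells, numbered from $0$. Its $i$-th \emph{track} is
the sequence of $i$-th coordinates of these cells. We view it as an
element $\xi_i$ of the ring $\Ft[X]/(X^N)$, with cell $k$ giving the
coefficient of $X^k$. Multiplication by $X$ shifts a track to the
right. Multiplication by
\[
S=1+X+\dots+X^{N-1}=(1+X)^{-1}
\]
replaces a track by its prefix sums.

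Let $\T_0$ be the synchronous system made of all the following
accumulators. There are finitely many, and they do not depend on $N$.
\begin{itemize}
\item A \emph{gate} has $H$ trivial, and $\theta_1$ is any permutation
of the set of cells.
\item For $i\ne j$, the \emph{adder} $\sigma_{ij}$ has $H=\Ft$. A cell
has weight $\xi_j$, and $\theta_h$ adds $h+\xi_j$ to its coordinate
$\xi_i$.
\item A \emph{report} has $H=\Gamma$. The weights of the cells are
arbitrary, and $\theta_h(c_\gamma)=c_{\gamma+h}$.
\end{itemize}
In all three cases the pivots have trivial weight. By
Lemma~\ref{lem:path}, each of these accumulators sends a block to a
block of the same width. A gate applies its permutation to every cell.
The adder $\sigma_{ij}$ performs $\xi_i\gets\xi_i+S\xi_j$. A report
adds the total weight of $u$ to the index of the pivot. All of them fix
the neutral letters. So a program over $\T_0$ acts on a product of
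blocks, neutral letters and their inverses by acting on each block
separately.

\begin{exa}
Showing only the first two coordinates, $\sigma_{21}$ has the path
\[
0\tr{(1,0)/(1,1)}1\tr{(0,0)/(0,1)}1\tr{c_\gamma/c_\gamma}1
\tr{(0,0)^{-1}/(0,1)^{-1}}1\tr{(1,0)^{-1}/(1,1)^{-1}}0 .
\]
The second half of the block brings the transducer back to its initial
state. This replaces the reset that a bireversible transducer cannot
perform.
\end{exa}

\subsection{Shifting a track}

\begin{lem}\label{lem:shift}
Let $i\neq j$. There is a uniform family of programs over $\T_0$,
indexed by a power of two $N\ge2$ and an integer $1\le k\le N$, that
perform $\xi_i\gets\xi_i+X^k\xi_j$ on every block of width $N$ and
change nothing else.
\end{lem}

\begin{proof}
Write $E_{ij}(P)$ for a program whose only effect is
$\xi_i\gets\xi_i+P\xi_j$. For all $i\ne j$, a gate provides $E_{ij}(1)$
and an adder provides $E_{ij}(S)$. Choosing a third track $l$, we can
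take
\begin{align*}
E_{ij}(P+P')&=E_{ij}(P);E_{ij}(P'),\\
E_{ij}(PP')&=E_{il}(P);E_{lj}(P');E_{il}(P);E_{lj}(P').
\end{align*}
Indeed, the second program restores $\xi_l$ and adds
$P\xi_l+P(\xi_l+P'\xi_j)=PP'\xi_j$ to $\xi_i$.

Writing $P^k=P^{\lceil k/2\rceil}P^{\lfloor k/2\rfloor}$ recursively,
we obtain $E_{ij}(P^k)$ as a product of at most
$4^{\lceil\log_2k\rceil}\le4k^2$ programs for $P$. Since $N$ is a power
of two, $(1+X)^N=1+X^N=1$. Thus $S^{N-1}=1+X$, that is,
\[
X=1+S^{N-1}.
\]
We apply the recursion once to obtain $S^{N-1}$, and once more to
obtain $X^k$.

Both recursions have depth at most $\log_2N$, and at most two distinct
exponents occur at each depth. This gives an SLP of size $O(\log N)$.
A letter of the program is specified by a branch of $O(\log N)$ bits
through the recursions, and is found by following that branch with one
exponent and two track numbers in memory. So the program can also be
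printed in space $O(\log N)$.
\end{proof}

\subsection{Simulating a machine}
\label{ssec:sim}

Let $\Sigma$ be a finite vector space over $\Ft$, and fix finitely many
polynomial-time functions $f:\Sigma^+\to\Gamma$. For each of them take
a deterministic machine with one two-way infinite tape. We require that
on an input $x$ of length $n$ it enters, within $D=D(n)\ge1$ steps, a
halting state that records $f(x)$, and that its configuration no longer
changes afterwards. The polynomial $D$ is the same for all the
machines.

A configuration is a sequence of tape symbols, one of which is paired
with a state. Encode these symbols and pairs by vectors of $\Ft^m$,
with $0$ standing for the blank. One step of the machine is then given
by a local rule $\lambda:(\Ft^m)^3\to\Ft^m$ with $\lambda(0,0,0)=0$.
Let $\kappa_0:\mathbb Z\to\Ft^m$ be the initial configuration, with the
input in positions $0,\dots,n-1$ and the head in position $0$, and put
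\[
\kappa_{t+1}(j)=\lambda\big(\kappa_t(j-2),\kappa_t(j-1),\kappa_t(j)\big).
\]
Thus $\kappa_t$ is the configuration at time $t$, translated $t$
positions to the right. It vanishes outside $[0,n+2t)$.

We choose $K$ so that a cell consists of a \emph{data} field in
$\Sigma$, three \emph{marker} bits, and five \emph{registers}
$z,z',y_0,y_1,y_2$ in $\Ft^m$. Put $W=n+2D+2$, and let $N$ be the least
power of two with $N\ge(D+1)W$. For $0\le j<W$, we say that cell $kW+j$
lies in \emph{segment} $k$ at \emph{offset} $j$.

For $x\in\Sigma^n$, let $u(x)$ be the following sequence of $N$ cells.
The data fields spell $x$ followed by zeros. The first marker is set in
cell $0$, the second in cells $0,\dots,n-1$, and the third throughout
segment $D$. All other marker bits and all registers are zero. We write
\[
B(x,\gamma)=u(x)\,c_\gamma\,u(x)^{-1}.
\]
After its first $n$ cells, $u(x)$ is a product of three powers of
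single letters.

\begin{prop}\label{prop:eval}
For each of the functions $f$, there is a uniform family of programs
$\Eval_{f,n}$ over $\T_0$ such that $\Eval_{f,n}$ sends $B(x,\gamma)$
to $B(x,\gamma+f(x))$ for all $x\in\Sigma^n$ and $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
The value $\kappa_0(j)$ is determined by the data field and the markers
of cell $j$. Let $\mathit{Init}$ be a gate that adds it to $z$. Let
$\Step$ be the following program:
\begin{enumerate}
\item for $k=0,1,2$, perform $y_k\gets y_k+X^{W+k}z$, track by track,
using Lemma~\ref{lem:shift};
\item apply the gate $z'\gets z'+\lambda(y_2,y_1,y_0)$;
\item repeat (1), which resets $y_0,y_1,y_2$ to zero;
\item apply the gate that exchanges $z$ and $z'$.
\end{enumerate}
Let $z_t(i)$ be the register $z$ of cell $i$ after
$\mathit{Init};\Step^t$ has been applied to $B(x,\gamma)$. Put
$z_{-1}=0$, and $z_t(i)=0$ for $i<0$. For $0\le i<N$ we have
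\begin{equation}\label{eq:second}
z_{t+1}(i)=z_{t-1}(i)+
\lambda\big(z_t(i-W-2),\,z_t(i-W-1),\,z_t(i-W)\big).
\end{equation}
We prove two statements by induction on $t\le D$.
\begin{itemize}
\item[(a)] If $z_t$ is nonzero in segment $k$ at offset $j$, then
$k\le t$ and $j<n+2k$.
\item[(b)] For $0\le j<W$, we have $z_t(tW+j)=\kappa_t(j)$.
\end{itemize}
Both hold for $t=0$. Suppose that they hold up to some $t<D$.

By \eqref{eq:second}, a nonzero value of $z_{t+1}$ comes either from a
nonzero value of $z_{t-1}$ in the same cell, or from a nonzero value of
$z_t$ situated $W$, $W+1$ or $W+2$ cells to the left. In the second
case, let that value lie in segment $k\le t$ at offset $j<n+2k$. Since
$j+2<n+2(k+1)<W$, the new value lies in segment $k+1$ at an offset less
than $n+2(k+1)$. This proves (a).

For (b), apply \eqref{eq:second} with $i=(t+1)W+j$. The term
$z_{t-1}(i)$ vanishes by (a). The arguments of $\lambda$ are
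$z_t(tW+j')$ for $j'=j-2,\,j-1,\,j$. If $j'\ge0$, this is
$\kappa_t(j')$ by (b). If $j'<0$, then $tW+j'$ is either negative or at
one of the last two offsets of segment $t-1$, so
$z_t(tW+j')=0=\kappa_t(j')$ by (a). Hence $z_{t+1}(i)=\kappa_{t+1}(j)$.

Put $\Run=\mathit{Init};\Step^D$. After $\Run$, the registers $z$ of
segment $D$ hold the final configuration. Let $\rho$ be the report that
gives weight $\delta\in\Gamma$ to a cell whose third marker is set and
whose register $z$ contains a halting state recording $\delta$. Exactly
one cell of the block is of this kind, so $\rho$ adds $f(x)$ to the
index of the pivot. The action of $\Run$ on the cells does not depend
on the pivot. We can therefore take
\[
\Eval_{f,n}=\Run;\rho;\Run^{-1}.
\]
This family is uniform by Lemma~\ref{lem:shift}.
\end{proof}

\subsection{The word problem of automatic groups}

We handle compressed words by padding. If a language $L'$ can be
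decided in time (respectively space) $2^{q(n)}$ for a polynomial $q$,
then
\[
\mathrm{pad}(L')=\{\,w\,\square^{2^{q(|w|)}}\mid w\in L'\,\}
\]
belongs to P (respectively PSPACE), where $\square$ is a new letter.
Combining Propositions~\ref{prop:upper}, \ref{prop:group} and
\ref{prop:eval} gives our first main result.

\begin{thm}\label{thm:sync}
There is a biautomatic group whose word problem is $\cl{P}$-complete
and whose compressed word problem is $\cl{EXPTIME}$-complete. It acts
freely and cocompactly on a product of two regular trees.
\end{thm}

\begin{proof}
Let $L'$ be EXPTIME-complete. Let $L$ be the union, over disjoint
alphabets, of $\mathrm{pad}(L')$ and a P-complete language. Embed the
alphabet of $L$ in a vector space $\Sigma$, and let $f(x)$ be $0$ if
$x\in L$ and a fixed nonzero vector otherwise. Take $G=G(\T_0)$ for
this function $f$. Only hardness remains to be shown.

For $x\in\Sigma^n$, the word
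\[
\Eval_{f,n}\;B(x,0)\;\Eval_{f,n}^{-1}\;B(x,0)^{-1}
\]
represents $u(x)\,c_{f(x)}c_0^{-1}\,u(x)^{-1}$. Since $F(A)$ embeds in
$G$, it represents $1$ exactly when $x\in L$. It can be computed from
$x$ in logarithmic space, which proves P-hardness.

If $x=w\,\square^{2^{q(|w|)}}$, then $n$ has polynomially many binary
digits in $|w|$, and $u(x)$ is a product of $O(|w|)$ letters and four
powers of letters. So an SLP for the word above can be computed from
$w$ in polynomial time. This reduces $L'$ to the compressed word
problem.
\end{proof}

By the time hierarchy theorem, the compressed word problem of this
group has no polynomial-time solution. This consequence needs no
complexity assumption.

\section{Asynchronous transducers and space-bounded machines}
\label{sec:async}

A program over $\T_0$ costs the same however many blocks it acts on. We
exploit this by working on exponentially many blocks at once.
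Lemma~\ref{lem:product} expresses a problem in PSPACE as a long product
of permutations. Lemma~\ref{lem:create} creates one block for each
factor, and Lemma~\ref{lem:number} lets every block learn its own
position. Each block then computes its factor, and
Proposition~\ref{prop:reduce} tests the product.

\subsection{Polynomial space as a long product}

The next lemma is a form of the theorem of Cai and Furst \cite{CF}. We
include the proof, which follows Barrington \cite{Bar}.

\begin{lem}\label{lem:product}
Let $L\in\cl{PSPACE}$. There are a polynomial $d\ge1$ and a function
$\beta(w,j)\in\Sym$, computable in polynomial time from $w$ and the
binary digits of $j\ge0$, such that $\beta(w,j)=1$ for
$j\ge5^{d(|w|)}$, and
\[
w\in L\iff\beta(w,0)\,\beta(w,1)\,\beta(w,2)\cdots=1 .
\]
\end{lem}

\begin{proof}
PSPACE equals alternating polynomial time \cite{CKS}. So there are an
even-valued polynomial $d$ and a polynomial-time predicate $R$ such
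that $w\notin L$ if and only if
$\exists y_1\forall y_2\cdots\exists y_{d-1}\forall y_d\,R(w,y)$, where
the $y_i$ are bits. Two levels of NAND gates compute a disjunction of
conjunctions. Hence this formula is the value of a full binary tree of
NAND gates of depth $d$, with leaves $R(w,y)$.

Some commutator of two $5$-cycles is a $5$-cycle \cite{Bar}, and all
$5$-cycles are conjugate in $\Sym$. For each $5$-cycle $g$ we can
therefore fix $5$-cycles $g_0,g_1$ with
$g_0g_1g_0^{-1}g_1^{-1}=g^{-1}$. For a node $v$ of height $k$, we
define a sequence $P(v,g)$ of $5^k$ permutations whose product is $g$
if $v$ is true and $1$ otherwise. For a leaf it has the single term $g$
or $1$. For a node with children $v_0,v_1$ it is the concatenation
\[
P(v_0,g_0)\;P(v_1,g_1)\;P(v_0,g_0^{-1})\;P(v_1,g_1^{-1})\;(g,1,\dots,1).
\]
The first four parts have product $g^{-1}$ if both children are true
and $1$ otherwise, as required.

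Let $\beta(w,j)$ be term number $j$ of $P(\text{root},g)$ for a fixed
$g$, or $1$ if there is no such term. It is found by descending the
tree along the base-$5$ digits of $j$.
\end{proof}

\subsection{The system}

Fix $L\in\cl{PSPACE}$, with $d$ and $\beta$ as above. For an input $w$,
put
\[
d=d(|w|),\qquad \ell=5d+1,\qquad n=|w|+\ell+1 .
\]
We use the construction of Section~\ref{ssec:sim}. A data field now
consists of an input symbol, encoded by a nonzero vector or left zero,
and three bits $\varepsilon,\alpha,\mu$. The corresponding tracks are
called \emph{parity}, \emph{address} and \emph{mask}.

For $j\ge0$ and $1\le i\le\ell$, let $x_{j,i}\in\Sigma^n$ be the data
word whose input symbols spell $w$ followed by zeros, whose $n$ parity
bits all equal $b_0(j)$, and whose other two tracks are
\[
\alpha=\sum_{k<i}b_k(j)(1+X)^k,\qquad \mu=(1+X)^i .
\]
These polynomials have degree less than $n$. The word $x_{j,1}$ depends
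only on the parity of $j$. We write addresses in the basis
$((1+X)^k)_{k<n}$ because multiplication by $1+X$ is invertible, so the
mask can be advanced in place.

Let $\gamma_0,\gamma_1$ be the first two basis vectors of $\Gamma$, and
write $h_0,h_1$ for the corresponding coordinates of $h\in\Gamma$.
Since $|\Gamma|=128\ge|\Sym|$, we can also fix an injective coding of
$\Sym$ in $\Gamma$. Given a data word $x$, let $a_0,a_1,\dots$ be the
coordinates of its address in the basis above, and let $i$ be the
degree of its mask. We use two polynomial-time functions, both taken to
be $0$ on inputs where their description makes no sense:
\begin{itemize}
\item $f_1(x)=\gamma_{a_0}$ if $a_0=a_1=\dots=a_{i-1}$, and $f_1(x)=0$
otherwise;
\item $f_2(x)$ is the code of $\beta\big(w,\sum_ka_k2^k\big)$, where
$w$ is the input written in $x$.
\end{itemize}
These functions determine $A$ and $\T_0$. The system $\T_1$ consists of
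$\T_0$ and the following transducers.
\begin{itemize}
\item The automorphism $\varphi$ given by $r\mapsto rsr$ and
$s\mapsto rs$, fixing the other letters.
\item For each cell or pivot $a$, the automorphism $\nu_a$ given by
$r\mapsto ra$, fixing the other letters. We put
$\nu_{a^{-1}}=\nu_a^{-1}$.
\item The accumulator $\chi$ with $H=\Gamma$, in which the pivot
$c_\gamma$ has weight $\gamma$. On a cell with bits
$\varepsilon,\alpha,\mu$, the permutation $\theta_h$ performs
$\alpha\gets\alpha+\mu\,(\varepsilon+h_{1-\varepsilon})$.
\item The accumulator $\tau$ with $H=\Sym$, in which the weight of
$c_\gamma$ is the permutation coded by $\gamma$, or $1$ if there is
none. For $h\ne1$, the permutation $\theta_h$ exchanges $e$ and $e'$.
\end{itemize}
In $\chi$ and $\tau$ the permutations $\theta_h$ move only letters of
trivial weight, so these are indeed accumulators. The system depends on
$L$ but not on $w$.

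An \emph{array} is a word $VeV^{-1}$, where $V$ is a concatenation of
blocks and of letters $r$ and $s$. Its blocks are those of $V$,
numbered from $0$ from left to right. Programs over $\T_0$ send arrays
to arrays and act on each block separately.

\subsection{Creating the blocks}

\begin{lem}\label{lem:create}
Write $B(x_{0,1},0)\,B(x_{1,1},0)=a_1\cdots a_k$, with
$a_1,\dots,a_k\in A^{\pm1}$. The program
\[
\mathit{Create}_w=\varphi^{3d}\,;\,(\nu_{a_1}\cdots\nu_{a_k})
\]
sends $rer^{-1}$ to an array with $M$ blocks, where
$5^d\le M\le2^\ell$ and block $j$ is $B(x_{j,1},0)$.
\end{lem}

\begin{proof}
Each application of $\varphi$ to a positive word in $r,s$ at least
doubles the number of letters $r$, and at most triples the length. So
$\varphi^{3d}(r)$ is a positive word with between $8^d$ and $27^d$
letters $r$. The word $\nu_{a_1}\cdots\nu_{a_k}$ acts as the
automorphism $r\mapsto ra_1\cdots a_k$, which inserts the two blocks
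after every $r$. All these automorphisms fix $e$. We obtain an array
with $2\cdot8^d\le M\le2\cdot27^d\le2^\ell$ blocks, which alternate
between $B(x_{0,1},0)$ and $B(x_{1,1},0)$.
\end{proof}

\subsection{Numbering the blocks}

The next binary digit of a position is a parity of carries from earlier
positions. An accumulator that collects carries changes state in the
middle of a block, and this could destroy the symmetry between its two
halves. The accumulator $\chi$ avoids the problem by letting even
blocks listen only to odd blocks, and conversely.

\begin{lem}\label{lem:number}
There is a uniform family of programs $\Next_n$ with the following
property. If $1\le i<\ell$, then $\Next_n$ sends any array whose blocks
are $B(x_{j,i},0)$, for $0\le j<M$, to an array whose blocks are
$B(x_{j,i+1},0)$.
\end{lem}

\begin{proof}
First apply $\Eval_{f_1,n}$. By Proposition~\ref{prop:eval}, the index
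of pivot $j$ becomes $\gamma_0$ if $j\equiv0\pmod{2^i}$, becomes
$\gamma_1$ if $j\equiv-1\pmod{2^i}$, and remains $0$ otherwise. As
$i\ge1$, the first case concerns only even blocks and the second only
odd blocks.

Next apply $\chi$. By Lemma~\ref{lem:path}, the array $VeV^{-1}$ is
sent to $V'eV'^{-1}$, where $V'$ is the output of $\chi$ on $V$. Let
$h$ be the state in which $\chi$ enters block $j$, and let
$\varepsilon=b_0(j)$. Within this block, only the pivot can change the
state, and it does not change the coordinate $h_{1-\varepsilon}$. Every
cell of the block with mask bit $1$ has parity bit $\varepsilon$, and
the other cells are fixed in every state. So the two halves of the
block are transformed in the same way. The result is a block with the
same pivot, whose address has increased by
$(\varepsilon+h_{1-\varepsilon})(1+X)^i$.

We claim that $\varepsilon+h_{1-\varepsilon}=b_i(j)$. If $j$ is even,
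$h_1$ is the parity of the number of $j'\in[0,j)$ with
$j'\equiv-1\pmod{2^i}$, and this number is $\lfloor j/2^i\rfloor$. If
$j$ is odd, $h_0$ is the parity of the number of multiples of $2^i$ in
$[0,j)$, and this number is $\lfloor j/2^i\rfloor+1$. The claim holds
in both cases, so the address is now that of $x_{j,i+1}$.

The mask and the first $i$ coordinates of the address have not changed,
so neither has the value of $f_1$. A second application of
$\Eval_{f_1,n}$ therefore resets every pivot to $c_0$.

It remains to advance the mask. Let $y$ be one track of a register,
which is zero at this point. Perform
\[
y\gets y+(1+X)\mu,\qquad \mu\gets\mu+Sy,
\]
using a gate, Lemma~\ref{lem:shift} and an adder, and then exchange
$\mu$ and $y$ with a gate. Since $S(1+X)=1$, this multiplies the mask
by $1+X$ and leaves $y$ zero.

Let $\Next_n$ be the whole sequence. It is uniform and does not depend
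on $i$.
\end{proof}

\subsection{The word problem of asynchronously automatic groups}

\begin{prop}\label{prop:reduce}
Define the program $\pi_w$ and the word $\Omega_w$ by
\[
\pi_w=\mathit{Create}_w\,;\,\Next_n^{\ell-1}\,;\,\Eval_{f_2,n},
\qquad
\Omega_w=\pi_w\;rer^{-1}\;\pi_w^{-1}.
\]
Then $w\in L$ if and only if $\tau\,\Omega_w\,\tau^{-1}\,\Omega_w^{-1}$
represents $1$ in $G(\T_1)$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:create} and \ref{lem:number}, the first two parts of
$\pi_w$ send $rer^{-1}$ to an array with blocks $B(x_{j,\ell},0)$, for
$0\le j<M$. As $M\le2^\ell$, the address of block $j$ holds all the
digits of $j$. By Proposition~\ref{prop:eval}, $\Omega_w$ thus
represents an array $VeV^{-1}$ in which pivot $j$ carries the code of
$\beta(w,j)$.

The accumulator $\tau$ copies $V$ unchanged and reaches the state
$\beta(w,0)\cdots\beta(w,M-1)$. As $M\ge5^d$, Lemma~\ref{lem:product}
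shows that this state is $1$ exactly when $w\in L$. By
Lemma~\ref{lem:path}, $\tau$ sends $VeV^{-1}$ to itself if $w\in L$,
and to $Ve'V^{-1}$ otherwise. These are distinct elements of $F(A)$,
which embeds in $G(\T_1)$.
\end{proof}

Together with Propositions~\ref{prop:upper} and \ref{prop:group}, this
gives our second main result.

\begin{thm}\label{thm:async}
There is an asynchronously automatic group whose word problem is
$\cl{PSPACE}$-complete and whose compressed word problem is
$\cl{EXPSPACE}$-complete. It is an HNN extension of a finitely
generated free group, with finitely many stable letters and associated
subgroups of finite index.
\end{thm}

\begin{proof}
Let $L'$ be EXPSPACE-complete. Let $L$ be the union, over disjoint
alphabets, of $\mathrm{pad}(L')$ and a PSPACE-complete language, and
take $G=G(\T_1)$. Again only hardness remains to be shown.

The program $\pi_w$ is made of uniform families indexed by $d$, $\ell$
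and $n$, and of a letter-by-letter image of
$B(x_{0,1},0)B(x_{1,1},0)$. So the word in
Proposition~\ref{prop:reduce} is computable from $w$ in logarithmic
space, which proves PSPACE-hardness.

In $x_{0,1}$ and $x_{1,1}$ the parity bit is constant, and the address
and the mask vanish beyond the first two cells. If
$w=v\,\square^{2^{q(|v|)}}$, these two blocks are therefore products of
$O(|v|)$ letters and a bounded number of powers of letters. The
exponents, as well as $d$, $\ell$ and $n$, have polynomially many
binary digits in $|v|$. So an SLP for the word in
Proposition~\ref{prop:reduce} is computable from $v$ in polynomial
time. This reduces $L'$ to the compressed word problem.
\end{proof}

\begin{cor}
Every asynchronously automatic group has a polynomial-time word problem
if and only if $\cl{P}=\cl{PSPACE}$.
\end{cor}

Without any assumption, the space hierarchy theorem shows that for some
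$\epsilon>0$ the word problem of the group of Theorem~\ref{thm:async}
cannot be solved in space $n^\epsilon$. The lower bound also passes to
the two basic ways of combining free groups.

\begin{cor}\label{cor:amalgam}
There is an amalgamated product of two finitely generated free groups
along a finitely generated subgroup whose word problem is
$\cl{PSPACE}$-complete. The same is true of some HNN extension of a
finitely generated free group with a single stable letter and finitely
generated associated subgroups.
\end{cor}

\begin{proof}
We use a classical embedding. Write the group $G$ of
Theorem~\ref{thm:async} as an HNN extension of $F$ with stable letters
$t_1,\dots,t_k$ and isomorphisms $\psi_i:H_i\to H_i'$. Put
$F_1=F*F(y_1,\dots,y_k)$ and $F_2=F*F(z_1,\dots,z_k)$, using two copies
of $F$. These free groups have finitely generated subgroups
\[
C_1=F*y_1H_1y_1^{-1}*\dots*y_kH_ky_k^{-1},\qquad
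C_2=F*z_1H_1'z_1^{-1}*\dots*z_kH_k'z_k^{-1}.
\]
The identity of $F$ and the maps $\psi_i$ define an isomorphism
$C_1\to C_2$. Setting $t_i=z_i^{-1}y_i$ shows that the resulting
amalgamated product $G'$ of $F_1$ and $F_2$ is $G*F(z_1,\dots,z_k)$.
The HNN extension $G''$ of $F_1*F_2$ along the same isomorphism is
$G'*\mathbb Z$. Hardness passes from $G$ to $G'$ and $G''$. Membership
in PSPACE holds for $G''$ by Theorem~\ref{thm:bgss} and
Proposition~\ref{prop:upper}, and passes to its subgroup $G'$.
\end{proof}

\section{Conclusion}

An asynchronously automatic structure is a rational graph, and this
places the word problem in polynomial space. We have shown that the
reversibility imposed by a group does not lower this bound, even for a
free group extended along subgroups of finite index. The same
construction, without its length-changing transducers, shows that
automatic groups attain the polynomial-time bound. In both families the
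compressed word problem is exactly one exponential harder.

Our reductions increase lengths polynomially, so they do not locate the
word problem precisely within the context-sensitive languages. It would
be interesting to know whether some asynchronously automatic group
requires linear space. We also made no attempt to keep the number of
generators small, and we do not know whether the groups of
Theorems~\ref{thm:sync} and \ref{thm:async} can be chosen residually
finite.

\end{document}
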